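\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Linear syzygies of general polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The free resolution of a general $(1,7)$--polarized abelian surface was found by Manolache and Schreyer \cite{MS}, who used it to compactify the moduli space. Melliez and Ranestad \cite{MR} identified the surfaces on the boundary: they are translation scrolls of elliptic curves, tangent scrolls, and specializations of these. In large degree, or in higher dimension, even the shape of the resolution is unknown. One of its basic invariants is the length of the linear strand, the largest $p$ for which the Koszul group $K_{p,1}(A,L)$ is nonzero. For $K3$ surfaces, finding this length was the content of Voisin's proof of the generic Green conjecture \cite{Vo}.

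Using the two kinds of scrolls, and their analogues in every dimension, we prove the following.

\begin{theorem}
Let $(A,L)$ be a general polarized abelian variety of dimension $g\ge2$ and type $(d_1,\dots,d_g)$ with $d_{g-1}\le 2$, and let $p\ge1$. Then
\[
K_{p,1}(A,L)=0\qquad\text{if}\qquad h^0(L)<2^{g-1}\,\frac{(p+1)^2}{p}.
\]
According to the type of $L$, the linear strand is as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{r|l|l}
type of $L$ & $K_{p,1}\neq0$ for & $K_{p,1}=0$ for\\
\hline
$(1,2m)$ & $p\le m-3$ & $p\ge m-2$\\
$(1,2,\dots,2,2m)$ & $p\le m-3$ & $p\ge m-2$\\
$(2,\dots,2,2m)$ & $p\le 2m-3$ & $p\ge 2m-2$\\
$(1,2m+1)$ & $p\le m-3$ & $p\ge m-1$\\
$(1,\dots,1,d)$ & $p\le \frac{d+2}{2^g+1}-1$ & $p\ge \frac{d}{2^{g-1}}-2$
\end{tabular}
\end{center}
The middle column holds for every polarized abelian variety of the given type.
\end{theorem}

The first line is the analogue of Voisin's theorem for abelian surfaces. The next two give the exact length in every dimension; the third says that the syzygies which Green and Lazarsfeld \cite{Gr} attach to $L=M\otimes M$ reach the end of the strand. The last two lines are not complete answers. For surfaces of odd degree one group is left undecided, and for type $(1,\dots,1,d)$ with $g\ge3$ the length is found only up to a factor of about two.

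In Section 2 we rewrite a linear syzygy as a tuple of tensors and follow it through two degenerations. The result is a tuple of theta functions on a power of an elliptic curve, agreeing to high order along the diagonals. Section 3 is the heart of the paper. There we let Dunkl operators act on such tuples. This forces the lowest Taylor term of a suitable tuple to have a precise shape, and the bound follows from one intersection number on a product of two elliptic curves. In Section 4 we construct syzygies and finish the proof.

Most work on syzygies of abelian varieties concerns the vanishing of $K_{p,2}$, that is, property $N_p$; see \cite{GP,Pa,KL,Ito,Ro}. For $K_{p,1}$, Aprodu and Lombardi \cite{AL} proved vanishing near the end of the resolution for powers of an ample bundle. On a $(1,d)$--polarized surface, Green's conjecture for the curves in $|L|$ (see \cite{Mo}) gives vanishing for $p\ge\lceil d/2\rceil$, two steps short of the theorem. I know of no earlier bound of the right order for $g\ge3$.

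The idea of computing syzygies on a tangent scroll or a carpet comes from the proofs of the generic Green conjecture in \cite{AFPRW,RS}. Our first degeneration is of the kind used in \cite{DHS}. The polynomial tuples of Section 3 are Terao's multiderivations \cite{Te}. The action of Dunkl operators \cite{Du} on them is a case of the theory of vector valued quasi-invariants of Berest and Chalykh \cite{BC}, and our elliptic operators are modelled on those of \cite{BFV}. What we need from these theories is proved below.

\subsection*{Notations}

We work over $\C$. For an ample line bundle $L$ on $A$ we put $V=H^0(A,L)$ and $N=\dim V=d_1\cdots d_g$. For $p\ge1$,
\begin{equation}\label{koszul}
K_{p,1}(A,L)=\ker\Big(\big(\textstyle\bigwedge^pV\otimes V\big)\big/\bigwedge^{p+1}V\longrightarrow \bigwedge^{p-1}V\otimes H^0(A,L^2)\Big),
\end{equation}
where the map is the Koszul differential. This group depends only on the algebraic equivalence class of $L$, since equivalent ample bundles are translates of each other. In a family it is the kernel of a map of vector bundles. The moduli space of a given type is irreducible, so either $K_{p,1}$ vanishes for the general member or it vanishes for none. Recall also that $K_{p,1}=0$ implies $K_{p+1,1}=0$.

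We always write $n=p+1$. The transposition of $a$ and $b$ in the symmetric group $\Sn$ is $s_{ab}$. The space of quadrics $I_A=\ker\big(S^2V\to H^0(A,L^2)\big)$ is regarded as a space of symmetric tensors in $V\otimes V$.

\section{Quadrics: a degeneration}

\subsection{Syzygies as tuples}

Let $I\subset V\otimes V$ be a space of symmetric tensors. For $i\ne j$, let $I_{ij}\subset V^{\otimes n}$ consist of the tensors all of whose contractions along the other $n-2$ factors lie in $I$. Put
\[
Z_n(I)=\Big\{(f_1,\dots,f_n)\in (V^{\otimes n})^n\ \Big|\ \sum f_i=0,\ \ f_i-f_j\in I_{ij}\text{ for all }i\neq j\Big\}.
\]

\begin{lemma}\label{tuples}
If $K_{n-1,1}(A,L)\ne0$, then $Z_n(I_A)\neq0$.
\end{lemma}

\begin{proof}
A nonzero class is represented by a tensor $F\in V^{\otimes n}$ that is alternating in the factors $2,\dots,n$, is not alternating in all $n$ factors, and is killed by multiplication of the first two factors. The last two conditions say that $F+s_{12}F$ is a nonzero element of $(I_A)_{12}$.

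Put $f_i=\operatorname{sgn}(w)\,wF$ for any permutation $w$ with $w(1)=i$; the choice of $w$ does not matter. Then $wf_i=\operatorname{sgn}(w)f_{w(i)}$ for all $w$, and $f_1-f_2=F+s_{12}F$. Hence $f_i-f_j$ is a nonzero element of $(I_A)_{ij}$ for all $i\ne j$. It remains to subtract from each $f_i$ the mean of the tuple.
\end{proof}

\begin{lemma}\label{limit}
Let $J$ and $I^{(r)}$, $r\ge1$, be spaces of symmetric tensors in $V\otimes V$. Suppose that $J$ contains every accumulation point of every sequence $Q_r\in I^{(r)}$. If $Z_n(I^{(r)})\neq0$ for all $r$, then $Z_n(J)\ne0$.
\end{lemma}

\begin{proof}
Choose an element of norm one in each $Z_n(I^{(r)})$ and pass to a convergent subsequence.
\end{proof}

\subsection{Translation scrolls and tangent scrolls}

Fix a type with $d_{g-1}\le2$, say $d_1=\dots=d_h=1$ and $d_{h+1}=\dots=d_{g-1}=2$, where $0\le h\le g-1$. Put
\begin{equation}\label{ek}
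k=2^h,\qquad e=d_g,\qquad\text{so that}\qquad N=2^{g-1}e/k .
\end{equation}
Fix $\tau$ in the upper half plane, and put $\omega=e\tau$, $\Lambda=\Z+\Z\omega$ and $E=\C/\Lambda$. Let $\Theta$ be the space of entire functions with
\[
\vartheta(x+1)=\vartheta(x),\qquad \vartheta(x+\omega)=\gamma(x)\vartheta(x),\qquad \gamma(x)=\exp(-\pi ie\omega-2\pi iex).
\]
It is the space of sections of a line bundle $\cN$ of degree $e$ on $E$. We view elements of $\Theta^{\otimes n}$ as functions of $x_1,\dots,x_n$.

\begin{prop}\label{degen}
Suppose that $K_{n-1,1}(A,L)\neq0$ for all $(A,L)$ of the given type. Then there are $f_1,\dots,f_n\in\Theta^{\otimes n}$, not all zero, such that $\sum f_i=0$ and each $f_i-f_j$ vanishes to order at least $2k$ along $x_i=x_j$.
\end{prop}

\begin{proof}
Let $D=\operatorname{diag}(d_1,\dots,d_g)$. For $\Omega$ in the Siegel upper half space, the torus $\C^g/(\Z^g+\Omega D\Z^g)$ has a line bundle of the given type. A basis of its sections is given by the series
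\[
\sum_{\nu}\exp(\pi i\,{}^t\nu\,\Omega\,\nu+2\pi i\,\nu\cdot z),
\]
where $\nu$ runs through a coset of $D\Z^g$ in $\Z^g$. On $\Z^{g-1}$ consider the positive definite form
\[
b(u)=\sum_{0\le i<j\le g-1}(u_i-u_j)^2,\qquad\text{where }u_0=0 .
\]
Let $B$ be its matrix and let $v=(1,2,4,\dots,2^{g-2})$, written as a column. For real $T,t>0$ we take
\[
\Omega=\begin{pmatrix} iTB& tv\\ t\,{}^tv&\tau\end{pmatrix}.
\]
Let $C\simeq(\Z/2)^{g-1-h}$ be the quotient of $\Z^{g-1}$ by $d_1\Z\oplus\dots\oplus d_{g-1}\Z$, and write $\bar u$ for the class of $u$ in $C$. Write $z=(y,x)\in\C^{g-1}\times\C$. Summing first over the last coordinate of $\nu$, we see that the sections are exactly the functions
\[
\sum_{u\in\Z^{g-1}}\exp\big(-\pi Tb(u)+2\pi i\,u\cdot y\big)\,\vartheta_{\bar u}(x+t\,u\cdot v),\qquad (\vartheta_c)_{c\in C}\in\Theta^C .
\]
This identifies $V$ with $\Theta^C$ for all $T$ and $t$.

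A symmetric tensor is now a family $Q=(Q_{c,c'})$ of elements of $\Theta\otimes\Theta$ with $Q_{c,c'}(x,x')=Q_{c',c}(x',x)$. Expand its image in $H^0(L^2)$ as a Fourier series in $y$, and use $2b(u)+2b(u')=b(u+u')+b(u-u')$. We find that $Q\in I_A$ if and only if, for all $s\in\Z^{g-1}$ and $x\in\C$,
\begin{equation}\label{quadric}
\sum_{u+u'=s}\exp\big(-\tfrac{\pi}{2} T\,b(u-u')\big)\,Q_{\bar u,\bar u'}(x+t\,u\cdot v,\ x+t\,u'\cdot v)=0 .
\end{equation}

\emph{First limit: $T\to\infty$, with $t$ fixed.} Let $w\in\{0,1\}^{g-1}$. The minimum of $b$ on $w+2\Z^{g-1}$ is attained only at $\pm w$. Indeed, on this coset the term $(u_i-u_j)^2$ is at least $1$ if $w_i\ne w_j$ and at least $0$ otherwise (with $w_0=0$), and all these bounds are attained together only for $u=\pm w$.

Given $c,c'\in C$ with $c-c'=\bar w$, choose $u^*$ in the class $c$ and take $s=2u^*-w$ in \eqref{quadric}. All the differences $u-u'$ are congruent to $w$ modulo $2$. The terms with $u-u'=\pm w$ are equal, by the symmetry of $Q$. Divide the equation by $\exp(-\frac\pi2Tb(w))$. If $Q$ stays bounded as $T\to\infty$, the sum of the other terms tends to zero, because $t$ is real and $Q_{\bar u,\bar u'}$ has period $1$ in each variable. So every limit of quadrics lies in the space $J_t$ of symmetric tensors such that
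\[
Q_{c,c'}(x+t\,w\cdot v,\ x)=0\quad\text{for all $x$, whenever } w\in\{0,1\}^{g-1}\text{ and }\bar w=c-c' .
\]
By Lemmas \ref{tuples} and \ref{limit}, $Z_n(J_t)\ne0$ for all $t>0$.

\emph{Second limit: $t\to0$.} Fix $c,c'$ and $x$, and let $Q\in J_t$. There are $k$ vectors $w\in\{0,1\}^{g-1}$ with $\bar w=c-c'$, and the numbers $w\cdot v$ are distinct and nonnegative. Since $c-c'=c'-c$ and $Q$ is symmetric, the function $z\mapsto Q_{c,c'}(x+z,x)$ vanishes at all the points $\pm t\,w\cdot v$. If $c\ne c'$ these are $2k$ distinct points. If $c=c'$ they are $2k-1$ points, but $Q_{c,c}$ is then a symmetric function vanishing on the diagonal, so the zero at $z=0$ is at least double.

In both cases there are at least $2k$ zeros, counted with multiplicity, in the disc $|z|\le 2^{g-1}t$. By Hurwitz's theorem, every limit as $t\to0$ lies in the space $J_0$ of symmetric tensors all of whose components vanish to order at least $2k$ along $x=x'$. Hence $Z_n(J_0)\neq0$.

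Finally, $V^{\otimes n}$ is a direct sum of copies of $\Theta^{\otimes n}$, indexed by $C^n$. Project a nonzero element of $Z_n(J_0)$ to a summand in which it is nonzero.
\end{proof}

\begin{rem}
For a surface of type $(1,d)$, the space $J_t$ consists of the quadrics through the translation scroll of the elliptic normal curve $E$ by the point $t$, and $J_0$ consists of the quadrics through its tangent scroll. For $d=7$ these are the first two kinds of degenerate surface in the classification of \cite{MR}.
\end{rem}

\section{Dunkl operators on an elliptic curve}

In this section $k\ge1$, $e\ge1$ and $n\ge2$ are arbitrary integers. Our aim is the following statement.

\begin{prop}\label{elliptic}
Let $f_1,\dots,f_n\in\Theta^{\otimes n}$ be not all zero, with $\sum f_i=0$. If each $f_i-f_j$ vanishes to order at least $2k$ along $x_i=x_j$, then
\[
(n-1)\,e\ \ge\ k\,n^2 .
\]
\end{prop}

The group $\Sn$ will act on $n$--tuples of functions on $\C^n$ by permuting both the variables and the entries: $(wf)_i(x)=f_{w^{-1}(i)}(w^{-1}x)$. Derivatives, and multiplication by functions, act entry by entry.

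\subsection{The local problem}

The facts on the Knizhnik--Zamolodchikov equations in the next proof are known; compare \cite{FV}.

\begin{lemma}\label{KZ}
Let $S\ne0$ be an $\Sn$--stable space of $n$--tuples of homogeneous polynomials of degree $\mu$ in $\xi_1,\dots,\xi_n$. Suppose that for every $\varphi\in S$ we have $\sum\varphi_i=0$, that $(\xi_i-\xi_j)^{2k}$ divides $\varphi_i-\varphi_j$, and that
\begin{equation}\label{singular}
\partial_a\varphi=k\sum_{b\ne a}\frac{\varphi-s_{ab}\varphi}{\xi_a-\xi_b}\qquad(a=1,\dots,n).
\end{equation}
Then $\mu=kn$, and the monomial $\xi_1^{kn}$ occurs in an entry of some element of $S$.
\end{lemma}

\begin{proof}
We may assume that $S$ is irreducible. Let $Y$ be the dual representation, and consider the Knizhnik--Zamolodchikov system for a $Y$--valued function $\Phi$,
\begin{equation}\label{kz}
\partial_a\Phi=k\sum_{b\ne a}\frac{(1-s_{ab})\Phi}{\xi_a-\xi_b},
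\end{equation}
in which $s_{ab}$ acts on the values only. The system is integrable, so off the diagonals its solutions form a local system of rank $\dim Y$.

By \eqref{singular}, the functions $\Phi_i$ defined by $\Phi_i(\xi)(\varphi)=\varphi_i(\xi)$ are solutions. They are not all zero, and their sum is zero. Every solution satisfies $\sum\xi_a\partial_a\Phi=k\,\kappa\,\Phi$, where $\kappa=\sum_{a<b}(1-s_{ab})$ is central and so acts by a scalar. Looking at the $\Phi_i$ we see that
\begin{equation}\label{euler}
k\,\kappa=\mu\quad\text{on }Y,
\end{equation}
and that all solutions are homogeneous of degree $\mu$.

\emph{Step 1: all solutions are polynomials.} Let $s=s_{ab}$, with eigenspaces $Y^\pm$. Take a general point of the hyperplane $\xi_a=\xi_b$ and the line through it along which only $z=\xi_a-\xi_b$ varies, $\xi_a+\xi_b$ being fixed. On this line \eqref{kz} reads
\[
\Phi'=\Big(\frac{k(1-s)}{z}+P(z)\Big)\Phi,
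\]
where $P=\sum P_qz^q$ is holomorphic and $sP(z)s=-P(-z)$. For a series $\sum y_rz^r$ the equation becomes
\[
\big(r-k(1-s)\big)y_r=\sum_{q\ge0}P_q\,y_{r-1-q}.
\]
For each $y_0\in Y^+$ there is a unique solution with $sy_r=(-1)^ry_r$ for all $r$. Indeed the right side lies in the correct eigenspace, and on it the operator on the left is $r$ for even $r$ and $r-2k$ for odd $r$, which is nonzero for $r\ge1$. In the same way, for each $y_{2k}\in Y^-$ there is a unique solution starting with $y_{2k}z^{2k}$ and having $sy_r=-(-1)^ry_r$. These series converge, as the singular point is regular, and together they span all solutions on the line.

So the monodromy around each diagonal is trivial. The solutions of \eqref{kz} are therefore single valued, and they extend holomorphically across the general point of each diagonal. By Hartogs' theorem they are entire, and being homogeneous they are polynomials.

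The group $\Sn$ acts on the space $\Sigma$ of solutions by $(w\Phi)(\xi)=w\,\Phi(w^{-1}\xi)$. The computation above shows that the $(-1)$--eigenspace of $s_{ab}$ on $\Sigma$ has dimension $\dim Y^-$, and that its elements are divisible by $(\xi_a-\xi_b)^{2k}$.

\emph{Step 2: $\mu=kn$.} For a subrepresentation $\Sigma'\subset\Sigma$, let $\epsilon(\Sigma')$ be the dimension of the $(-1)$--eigenspace of a transposition. The exterior product of a basis of $\Sigma'$ is a nonzero vector valued polynomial of degree $\mu\dim\Sigma'$. It is divisible by $(\xi_a-\xi_b)^{2k\epsilon(\Sigma')}$ for every pair $a<b$. Hence
\[
\mu\dim\Sigma'\ \ge\ k\,n(n-1)\,\epsilon(\Sigma').
\]
For $\Sigma'=\Sigma$ this is an equality, as one sees by taking the trace of \eqref{euler}. Since every subrepresentation has a complement, it is an equality for all $\Sigma'$.

Now $w\Phi_i=\Phi_{w(i)}$, so the $\Phi_i$ span a copy of the standard representation. It has dimension $n-1$ and $\epsilon=1$. This gives $\mu=kn$.

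\emph{Step 3: the monomial.} On the irreducible representation attached to a partition of $n$, the element $\kappa$ acts by $\binom n2$ minus the sum of the contents. This number is $0$ for $(n)$ and $n$ for $(n-1,1)$, and it increases strictly as the partition decreases in the dominance order. By \eqref{euler} and Step 2, $S$ is therefore the standard representation. On it, $X=\sum_{b\ne1}(1-s_{1b})$ has no eigenvalues other than $1$ and $n$.

Let $\delta$ be the largest degree in $\xi_1$ of an entry of an element of $S$, and let $\lambda(\varphi)$ be the tuple of coefficients of $\xi_1^\delta$ in $\varphi$. Multiply \eqref{singular} for $a=1$ by $\xi_1$ and compare coefficients of $\xi_1^\delta$. We get $\delta\,\lambda(\varphi)=k\,\lambda(X\varphi)$ for all $\varphi\in S$. As $\lambda\neq0$, it follows that $\delta=k$ or $\delta=kn$. But some $\varphi_1-\varphi_b$ is nonzero and divisible by $(\xi_1-\xi_b)^{2k}$, so $\delta\ge2k$. Hence $\delta=kn=\mu$.
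\end{proof}

\subsection{Construction}

Derivatives of theta functions are not theta functions, so we first enlarge $\Theta^{\otimes n}$. On meromorphic functions on $\C^n$ that have period $1$ in each variable, define commuting invertible operators
\[
(R_aF)(x)=\gamma(x_a)^{-1}F(x_1,\dots,x_a+\omega,\dots,x_n).
\]
Let $\cT$ be the space of such functions that are entire and are killed by some power of each $R_a-1$. It contains $\Theta^{\otimes n}$ and is stable under permutations and under the $R_a^{\pm1}$. It is also stable under the $\partial_a$, because $R_a\partial_a=(\partial_a-2\pi ie)R_a$ and $R_b\partial_a=\partial_aR_b$ for $b\neq a$.

Let $\cD\subset\cT^n$ be the space of tuples $f$ such that $\sum f_i=0$ and each $f_i-f_j$ vanishes to order at least $2k$ along every hyperplane $x_i-x_j=\lambda$, $\lambda\in\Lambda$. It is stable under $\Sn$ and under the $R_a^{\pm1}$, acting entry by entry. The tuple of Proposition \ref{elliptic} belongs to $\cD$.

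We need a substitute for the factor $1/(\xi_a-\xi_b)$ in \eqref{singular}.

\begin{lemma}\label{G}
For each $r\ge0$ there is a meromorphic function $G_r$ on $\C$, of period $1$, with the following properties.
\begin{enumerate}
\item[(i)] It is killed by a power of the difference operator $G(z)\mapsto G(z+\omega)-G(z)$.
\item[(ii)] It is holomorphic outside $\Lambda$. At each point of $q\omega+\Z$, $q\in\Z$, it has at most a simple pole, with residue $q^r$ (where $0^0=1$).
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the odd Jacobi theta function of $\Lambda$, and expand Kronecker's function in powers of $\alpha$:
\[
\frac{\theta'(0)\,\theta(z+\alpha)}{\theta(z)\,\theta(\alpha)}=\frac1\alpha+\sum_{r\ge0}G_r(z)\frac{(-2\pi i\alpha)^r}{r!}.
\]
The left side has period $1$ in $z$ and is multiplied by $\exp(-2\pi i\alpha)$ under $z\mapsto z+\omega$. So the difference of $G_r$ is a linear combination of $1,G_0,\dots,G_{r-1}$, which gives (i). The poles in $z$ are simple, lie in $\Lambda$, and have residue $\exp(-2\pi iq\alpha)$ at $q\omega$, which gives (ii).
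\end{proof}

For $a\ne b$ and $q\in\Z$ put $s_{ab}^{(q)}=s_{ab}R_a^{q}R_b^{-q}$. Let $\lambda\in q\omega+\Z$ and $z=x_a-x_b-\lambda$. A direct computation shows that on a single function $F$, displaying only the variables $x_a$ and $x_b$,
\begin{equation}\label{reflection}
\big(s^{(q)}_{ab}F\big)(x_a,x_b)=\exp(-2\pi ieqz)\,F(x_b+\lambda,\ x_a-\lambda).
\end{equation}
Thus $s_{ab}^{(q)}$ is the reflection in the hyperplane $z=0$, times a factor that equals $1$ on this hyperplane. On tuples it also exchanges the entries $a$ and $b$.

Let $f\in\cD$. Since $R_a-1$ and $R_b-1$ act nilpotently on $f$, the tuple $s_{ab}^{(q)}f$ is a polynomial in $q$:
\[
s_{ab}^{(q)}f=\sum_{r\ge0}q^rf^{ab,r},\qquad f^{ab,r}\in\cD,\qquad f^{ab,0}=s_{ab}f .
\]
We define
\[
\nabla_{ab}f=G_0(x_a-x_b)\,f-\sum_{r\ge0}G_r(x_a-x_b)\,f^{ab,r},
\qquad
T_af=\partial_af-k\sum_{b\ne a}\nabla_{ab}f .
\]
By Lemma \ref{G}(ii), near the hyperplane $z=x_a-x_b-\lambda=0$, with $\lambda\in q\omega+\Z$, we have
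\begin{equation}\label{polar}
\nabla_{ab}f=\frac{f-s_{ab}^{(q)}f}{z}+\sum_l u_l(z)\,f^{(l)},
\end{equation}
where the last sum is finite, the $u_l$ are holomorphic near $0$, and $f^{(l)}\in\cD$.

\begin{lemma}\label{stable}
If $f\in\cD$, then $T_af\in\cD$.
\end{lemma}

\begin{proof}
On the hyperplane $z=0$ we have $f_a=f_b$, so \eqref{reflection} shows that every entry of $f-s^{(q)}_{ab}f$ vanishes there. By \eqref{polar}, $\nabla_{ab}f$ is entire. Its entries are killed by a power of each $R_c-1$, by Lemma \ref{G}(i), since a tensor product of unipotent operators is unipotent. Hence $T_af\in\cT^n$. The sum of its entries is zero.

It remains to check the order of $(T_af)_i-(T_af)_j$ at a general point of a hyperplane $x_i-x_j=\lambda$. If $\{a,b\}\ne\{i,j\}$, the functions $G_r(x_a-x_b)$ are holomorphic at this point, so $\nabla_{ab}f$ satisfies the required condition. If $a\notin\{i,j\}$, so does $\partial_af$.

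We are left with the case $(i,j)=(a,b)$. By \eqref{polar} it is enough to treat the tuple
\[
\partial_af-k\,\frac{f-s_{ab}^{(q)}f}{z}.
\]
Write $f_a-f_b=z^{2k}u$. By \eqref{reflection}, the difference of the entries $a$ and $b$ of $s_{ab}^{(q)}f$ is $-z^{2k}u'$, where $u'=u$ on $z=0$. So the difference of the entries $a$ and $b$ of our tuple is
\[
2kz^{2k-1}u+z^{2k}\partial_au-kz^{2k-1}(u+u')=kz^{2k-1}(u-u')+z^{2k}\partial_au ,
\]
and this is divisible by $z^{2k}$.
\end{proof}

\subsection{The bound}

\begin{proof}[Proof of Proposition \ref{elliptic}]
By hypothesis $\cD\neq0$. Let $\mu$ be the least order of vanishing of an entry of an element of $\cD$ at a point $(o,\dots,o)$, the minimum being taken over all $o\in\C$. Fix an $o$ where it is attained, and put $\xi_i=x_i-o$.

Let $S$ be the space of Taylor terms of degree $\mu$, at this point, of the elements of $\cD$. It is nonzero and $\Sn$--stable, and its elements satisfy the first two conditions of Lemma \ref{KZ}. Let $f\in\cD$ have Taylor term $\varphi$. By \eqref{polar} with $\lambda=0$, the term of degree $\mu-1$ of $T_af$ is
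\[
\partial_a\varphi-k\sum_{b\ne a}\frac{\varphi-s_{ab}\varphi}{\xi_a-\xi_b}.
\]
It vanishes, by Lemma \ref{stable} and the minimality of $\mu$. So Lemma \ref{KZ} applies. It gives $\mu=kn$, and an index $i$ such that $\xi_1^{kn}$ occurs in the Taylor series of $f_i$ for some $f\in\cD$.

Let $\mathcal H$ be the space of the functions $F(x,y)=f_i(x,y,\dots,y)$, for $f\in\cD$. It is nonzero, because of the monomial $\xi_1^{kn}$. All its elements vanish to order at least $kn$ at every point of the line $x=y$, because $\mu=kn$ is the minimum over all $o$.

The operators $R_1$ and $R_2\cdots R_n$ induce commuting, locally unipotent operators on $\mathcal H$. They therefore have a common fixed vector $F\ne0$. This $F$ is a section of $\cN\boxtimes\cN^{n-1}$ on $E\times E$, vanishing to order at least $kn$ along the diagonal $\Delta$. An effective divisor on an abelian surface has nonnegative self-intersection, and $\Delta^2=0$. Hence
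\[
0\le\big(c_1(\cN\boxtimes\cN^{n-1})-kn\Delta\big)^2=2(n-1)e^2-2kn\cdot ne ,
\]
which is the required inequality.
\end{proof}

\section{Existence of syzygies}

\subsection{Rank two bundles}

The next construction is due to Voisin and to Aprodu and Nagel \cite{AN}. We include the short proof.

\begin{lemma}\label{ranktwo}
Let $\cE$ be a vector bundle of rank two on $A$ with $\det\cE=L$ and $h^0(\cE)\ge p+3$, where $p\ge1$. Suppose that $s\wedge s'\neq0$ in $V$ for any two linearly independent sections $s,s'$ of $\cE$. Then $K_{p,1}(A,L)\ne0$.
\end{lemma}

\begin{proof}
Choose independent sections $s,t_1,\dots,t_{p+2}$, and put $a_i=s\wedge t_i$ and $q_{ij}=t_i\wedge t_j$ in $V$. The $a_i$ are independent. Let $U$ be their span, let $\iota_i$ be the contractions with the dual basis, and put $\alpha=a_1\wedge\dots\wedge a_{p+2}\in\bigwedge^{p+2}U$. The element
\[
\sigma=\sum_{i<j}\iota_j\iota_i\alpha\otimes q_{ij}\ \in\ \textstyle\bigwedge^pU\otimes V
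\]
is a Koszul cycle, by the Pl\"ucker relations $a_iq_{jl}-a_jq_{il}+a_lq_{ij}=0$.

Suppose that $\sigma$ is the boundary of $\beta\in\bigwedge^{p+1}V$. All contractions of $\beta$ lie in $\bigwedge^pU$, so $\beta\in\bigwedge^{p+1}U$, say $\beta=\sum c_i\iota_i\alpha$. Comparing coefficients gives $q_{12}=c_1a_2-c_2a_1$. This says that $(t_1-c_1s)\wedge(t_2-c_2s)=0$, contrary to the hypothesis.
\end{proof}

\begin{prop}\label{exist}
Let $L$ be of type $(1,2m)$, $(1,2m+1)$ or $(1,2,\dots,2,2m)$. Then $K_{p,1}(A,L)\ne0$ for $1\le p\le m-3$.
\end{prop}

\begin{proof}
By semicontinuity we may take $(A,L)$ very general, so that $L$ generates the N\'eron--Severi group. It is then enough to find a slope semistable bundle $\cE$ of rank two with $c_1(\cE)=c_1(L)$ and $h^0(\cE)\ge m$. Indeed, if two independent sections had zero exterior product, they would lie in an invertible subsheaf of $\cE$. Its class would be a positive multiple of $c_1(L)$, contradicting semistability. So Lemma \ref{ranktwo} applies, with $L$ replaced by its translate $\det\cE$.

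For the types $(1,2m)$ and $(1,2,\dots,2,2m)$, doubling the first vector of a symplectic basis of the period lattice gives an isogeny $\pi\colon A'\to A$ of degree two such that $\pi^*L$ has type $(2,\dots,2,2m)$. So $\pi^*L=M^2$ with $h^0(M)=m$. Take $\cE=\pi_*M$. It has $m$ independent sections. Its pull-back is the direct sum of $M$ and a translate of $M$, so $\cE$ is semistable and $c_1(\cE)=c_1(L)$.

For type $(1,2m+1)$ we use a theorem of Yoshioka \cite[Theorem 0.1]{Yo}: on an abelian surface, for a primitive Mukai vector $(r,c_1,\chi)$ with $r>0$ and $c_1^2-2r\chi\ge2$, the moduli space of sheaves that are stable for a general polarization is nonempty. The vector $(2,c_1(L),m)$ has $c_1^2-2r\chi=2$. Let $\cE$ be the double dual of such a sheaf. It is slope semistable with $\chi(\cE)\ge m$, and $h^2(\cE)=0$ because its slope is positive. Hence $h^0(\cE)\ge m$.
\end{proof}

\subsection{End of the proof of the theorem}

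Suppose that $K_{p,1}(A,L)\ne0$ for the general member of a type with $d_{g-1}\le2$. Then it is nonzero for every member. Propositions \ref{degen} and \ref{elliptic} give $(n-1)e\ge kn^2$. By \eqref{ek} this means
\[
N\ \ge\ 2^{g-1}\,\frac{(p+1)^2}{p},
\]
which proves the first assertion. Since $(p+1)^2/p>p+2$, we get $K_{p,1}=0$ for $p\ge N/2^{g-1}-2$. In the five lines of the table, $N/2^{g-1}$ equals $m$, $m$, $2m$, $m+\frac12$ and $d/2^{g-1}$. This gives the last column.

We turn to the middle column. Lines one, two and four are Proposition \ref{exist}. For the third line we use the theorem of Green and Lazarsfeld \cite[Appendix]{Gr}: if $L=M_1\otimes M_2$ and $h^0(M_i)=r_i+1\ge2$, then $K_{r_1+r_2-1,1}(A,L)\neq0$. A bundle of type $(2,\dots,2,2m)$ is $M^2$ with $h^0(M)=m$. So $K_{2m-3,1}\neq0$ if $m\ge2$, and the same follows for all smaller $p\ge1$.

For the last line, the source and target of the map in \eqref{koszul} have dimensions $p\binom{N+1}{p+1}$ and $2^gN\binom{N}{p-1}$. The source is larger when
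\[
(N+1)(N-p+1)>2^gN(p+1),
\]
and this holds as soon as $N+2\ge(2^g+1)(p+1)$. \hfill$\square$

\begin{rem}
For $p=1$ the two bounds meet, for every type with $d_{g-1}\le2$. The general abelian variety of such a type has $I_A\ne0$ if and only if $N\ge2^{g+1}$, that is, if and only if the dimension count forces a quadric.
\end{rem}

\section{Some questions}

For a general surface of type $(1,2m+1)$ with $m\ge4$, the theorem leaves open the single group $K_{m-2,1}$. The construction of Proposition \ref{exist} would need a semistable bundle of rank two with Euler characteristic $m+1$, and Bogomolov's inequality excludes it. \emph{Is $K_{m-2,1}$ nonzero nevertheless?}

For type $(1,\dots,1,d)$ and $g\ge3$, the length of the linear strand divided by $d$ lies asymptotically between $1/(2^g+1)$ and $1/2^{g-1}$. \emph{Does this ratio have a limit, and what is it?}

Voisin's theorem holds for every $K3$ surface of Picard number one, whereas a degeneration argument only reaches the general member. \emph{Does the theorem hold for every abelian variety of Picard number one of the types considered?}

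\end{document}
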